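\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\nv}{{\rm nv}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Sym}{{\rm Sym}}

\begin{document}

\title{Rationally connected fibrations in symplectic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

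\maketitle

\tableofcontents

\section{Introduction}

Birational geometry studies a uniruled variety by fibering it into
rationally connected pieces. The basic fact about such fibrations is
the theorem of Graber, Harris and Starr \cite{GHS}: over a curve, they
have sections. Koll\'ar \cite{K2} and Ruan \cite{R} showed that
uniruledness is detected by Gromov-Witten invariants, and is therefore
a property of the symplectic structure.

Z. Tian \cite[Question 1.5]{T2} asked whether the sections are detected
as well, and called the expected answer a symplectic
Graber-Harris-Starr theorem. He proved that the answer depends only on
the generic fiber, and that it is positive over $\PP^1$ when the generic
fiber is a tower of rationally connected curves and surfaces. The
difficulty is that the space of stable sections has components of excess
dimension, whose contributions have no definite sign. Our first theorem
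answers the question for every rationally connected fiber and every base
curve.

\begin{theorem}\label{ghs}
Let $\pi:X\to B$ be a surjective morphism from a smooth complex
projective variety to a smooth projective curve of genus $g$. Suppose
that the general fiber is rationally connected. Then there are
$A\in H_2(X,\Z)$ with $\pi_*A=[B]$ and $\alpha_i\in H^*(X,\Q)$ such that
$$\langle\alpha_1,\cdots,\alpha_l\rangle^X_{g,A}\neq 0.$$
Moreover, for every $k$, some class $A$ with $\pi_*A=[B]$ has a nonzero
genus $g$ invariant with $k$ point insertions, if a class from the
Deligne-Mumford space is allowed.
\end{theorem}

Thus, for any tamed almost complex structure on any symplectic
deformation of $X$, every finite set lies on a stable curve of genus $g$
in a section class.

Our second problem concerns the maximal rationally connected (MRC)
fibration. Koll\'ar conjectured that it is a symplectic deformation
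invariant \cite[Conjecture 1.4]{T2}. Since it is only a rational map, one
asks this of the dimension and the cohomology class of its general fiber.

\begin{theorem}\label{mrc}
Suppose that two smooth complex projective varieties are symplectic
deformation equivalent. Then the general fibers of their MRC fibrations
have the same dimension, and their cohomology classes are proportional.
\end{theorem}

We do not determine the constant of proportionality. When one quotient
is a point, Theorem \ref{mrc} is the invariance of rational connectedness
conjectured in \cite{K2}. That case was proved for threefolds by Voisin
and Tian \cite{V,T1}, for some fourfolds in \cite{T3}, for low degree
complete intersections in homogeneous spaces by Starr \cite{St}, and for
toric varieties by Tausik \cite{Ta}. The statement about the MRC
fibration was known for threefolds \cite{T1,T2}.

The strategy resembles that of Hu and Ruan \cite{HR}. They degenerate to the
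normal cone of a divisor, use positivity to remove obstructions, and
carry a nonvanishing statement from the divisor to the ambient space by
a triangular comparison of the kind introduced in \cite{MP}. Our divisor
is a fiber of $\pi$, whose normal bundle is trivial. We supply the
positivity instead by a second divisor, supported on the bubbles of the
domain, with very positive conormal bundle. It defines a {\em naive}
class, which retains only locally smoothable bubbles. Naive invariants
with general point insertions count actual curves. We show by an
estimate in large degree that the naive invariants of sections cannot
all vanish. A comparison theorem then expresses naive invariants through
Gromov-Witten invariants.

Several tools are borrowed. The local model of a bubble is close to
Drinfeld's Newton groupoid \cite{Dr}, and the use of a main component
recalls \cite{VZ}. We use Givental's polynomiality argument \cite{G},
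Braverman's view of the $J$-function as an equivariant volume \cite{Br},
and a gauge estimate modelled on Iritani's \cite{I}. The comparison is
analogous to those of quasimap theory \cite{CK,O}.

Section two constructs the naive classes and their degeneration formula.
Section three proves a vanishing theorem, a growth estimate and a
nonvanishing theorem for based sections. Section four contains the
comparison with Gromov-Witten invariants. Theorems \ref{ghs} and
\ref{mrc} are proved in section five.

\section{Preliminaries}

Varieties are complex and (co)homology is rational. We write $\cH(X)$
for the even cohomology, $(\ ,\ )$ for the Poincar\'e pairing, and ${}^*$
for adjoints. Degrees of curves are taken with respect to a sufficiently
high multiple $H$ of an ample class.

\subsection{GW-invariants}

For $\kappa\in H^*(\overline{\mathcal M}_{g,l})$ we write
$\langle\kappa\mid\alpha_1,\cdots,\alpha_l\rangle^X_{g,A}$ for the
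Gromov-Witten invariant, omitting $\kappa$ when it is $1$. The algebraic
invariants satisfy the splitting and divisor axioms \cite{B} and agree
with the symplectic ones \cite{LT}. Curve classes are taken modulo
torsion.

A class $A$ and homogeneous $\gamma_1,\cdots,\gamma_l\in\cH(X)$,
$l\geq1$, define an operator $O$ on $\cH(X)$ by
$(Oa,b)=\langle a,\gamma_1,\cdots,\gamma_l,b\rangle^X_{0,A}$. A {\em chain}
is a composite of such operators. Let $W(X)$ be the span of the images
of $[pt]$ under all chains. It is a graded subspace and a symplectic
deformation invariant.

\begin{lemma}\label{chain}
Suppose that $O_1,\cdots,O_k$ are chains and that, in the stable range,
$\langle O_1[pt],\cdots,O_k[pt],\alpha_1,\cdots,\alpha_l\rangle_{g,A}\neq0$.
Let $A'$ be the sum of $A$ and all classes in the chains. Then some
$\langle\kappa\mid[pt],\cdots,[pt],\cdots\rangle_{g,A'}$ with $k$ point
insertions is nonzero.
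\end{lemma}

\begin{proof}
Take the boundary stratum with one vertex of genus $g$ and $k$ strings
of rational vertices, one vertex for each operator. By the splitting
axiom its invariant is a finite sum over the distributions of $A'$ among
the vertices, and the given number is one term. Additional divisor
insertions multiply the terms by an arbitrary monomial in the
distribution. Polynomials separate finitely many points, so one of the
resulting sums is nonzero.
\end{proof}

\subsection{Naive classes}\label{naive}

We use two foundational results. First, if $E\to\fM$ is proper,
representable and of finite Tor-dimension, then $\Map_\fM(E,X)$ is a
derived higher Artin stack, with relative tangent complex
$R\Gamma(E,f^*T_X)$ \cite{HP}. Second, a {\em quasi-smooth} morphism of
such stacks, meaning one with perfect tangent complex in degrees
$\leq1$, has a Gysin map on Borel-Moore homology. Gysin maps are
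compatible with composition and base change and recover the usual
virtual classes. They are computed by specializing to the normal cone
inside the normal bundle stack \cite{Kh,AP}.

Let $\cP\to S$ be a family of nodal curves over a smooth base, with trees
as dual graphs. A {\em modification} of $\cP_s$ is a map $\rho:C\to\cP_s$
from a nodal curve which contracts some trees of rational curves, the
{\em bubbles}, and is an isomorphism elsewhere. The other components are
{\em principal}. Let $\fM$ be the stack of modifications whose components
carry non-negative weights of sum $d$, every contracted component of
weight zero having at least three nodes. Let $\mathcal C$ be its universal
curve.

We may declare a node or a section of $\cP$ {\em forbidden}, and pass to
the open substack with no bubble over it. In our families $\cP$ is smooth
at the nodes which are not forbidden. Hence $\fM$ is locally a fiber
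product over $S$ of smooth stacks flat over $S$, one for each bubble.

Fix $m$ so large that $T_X(mH)$ is globally generated. Let $\mathcal L$ be
a line bundle on $\mathcal C$ whose degree on each contracted component is
$m$ times its weight. Locally over $\cP\times_S\fM$ it exists and is
unique up to isomorphism. So we have an ideal
\begin{equation}\label{ideal}
\cI={\rm image}\,\big(\mathcal L\otimes\rho^*\rho_*\mathcal L^{-1}
\longrightarrow\cO_{\mathcal C}\big),
\end{equation}
which is locally over $\cP\times_S\fM$ a quotient of a sum of copies of
$\mathcal L$. Its zero scheme $E$ is supported on the bubbles. Near each
bubble, $E$ is pulled back from the corresponding smooth factor of $\fM$,
so it has finite Tor-dimension.

Let $G$ be the derived stack of maps $f:C\to X$ whose degrees are the
weights. Let $\cY_X\subset\Map_\fM(E,X)$ be the open substack defined by
the same condition on contracted components. Restriction
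$r:G\to\cY_X$ has tangent complex $R\Gamma(C,f^*T_X\otimes\cI)$, so it is
quasi-smooth.

\begin{definition}
Let $\cY_X^\nv$ be the closure in $\cY_X$ of the locus without bubbles.
The naive class is $[G]^\nv=r^![\cY_X^\nv]$.
\end{definition}

Suppose that all nodes are forbidden. Then $E$ is a Cartier divisor on
$\mathcal C$, and $f^*T_X(-jE)$ is globally generated on the bubbles for
$j\geq1$. So a formal family in $\cY_X$ extends to a family of maps on the
formal neighborhood of the bubbles.

In this case we can also interpolate between the naive and virtual
classes. Consider the normal cone of the quasi-smooth morphism
$\cY_X\to S$. The generic point of each of its components determines a
divisor on $\cP_s$, namely the positions of the bubbles counted with
their weights. If this divisor has degree $e$, take the closure of its
graph in the product of the cone with $\Sym^e(\cP/S)$. Give this closure
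the multiplicity of the component times $u^e$. Sum over components,
intersect with the zero section of the normal bundle stack, and apply
$r^!$. We get a class $[G]_u$ on $\coprod_eG\times_S\Sym^e(\cP/S)$, whose
support is finite over $G$. After pushing forward to $G$,
\begin{equation}\label{ends}
[G]_1=[G]^{vir},\qquad [G]_0=[G]^\nv.
\end{equation}
For the second equality, note that the term $e=0$ gives a top
dimensional class on $\cY_X^\nv$ with generic multiplicity one.

For $\alpha\in\cH(X)$ and a section $x$ in the smooth locus of $\cP\to S$,
let $\kappa_\alpha$ and $\alpha(x)$ be the integrals of $f^*\alpha$ and
$f^*\alpha\cdot\rho^*[x]$ over the fibers of the universal curve. They are
cohomology classes on $G$, and virtual integrals of products of the
$\kappa_\alpha$ are primary invariants. Let $h(x)$ be the class in
$\Sym^e(\cP/S)$ of the divisors containing $x$.

Now let $\pi:X\to B$ be a fibration over a curve. Suppose that each
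$\cP_s$ is $B$ with rational trees attached, and let $\beta:C\to B$ be the
contraction. Let $G^\pi$ and $\cY^\pi$ be the derived loci $\pi f=\beta$
in $G$ and $\cY_X$. For $\cP=B$, the stack $G^\pi$ is the usual space of
genus $g$ stable maps in section classes. We need two constructions.
\begin{enumerate}
\item[(a)] If all nodes are forbidden, we define $[G^\pi]_u$ by pulling
back along $G^\pi\to\cY_X$. This map is quasi-smooth, because
$H^1(f^*T_X\otimes\cI)\to H^1(\beta^*T_B)=H^1(B,T_B)$ is onto.
\item[(b)] If the rational principal components lie over regular values
of $\pi$, we define $[G^\pi]^\nv$ by pulling back the closure
$\cY^{\pi,\nv}\subset\cY^\pi$ of the locus without bubbles. The map
$G^\pi\to\cY^\pi$ is quasi-smooth. Indeed, the cokernel of $f^*d\pi$ is a
quotient of $\beta^*T_B$ supported on bubbles, so by (\ref{ideal}) its
tensor product with $\cI$ has no $H^1$.
\end{enumerate}

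We shall use the following {\em substitution} twice. Call a family over
$\C[[w_1,\cdots,w_l,\epsilon]]$ a {\em smoothing} if its domain is smooth
for $\epsilon\neq0$. Let a variety map to the naive cycle. After passing
to an \'etale cover of a dense open subset, its completion at any point
is the locus $\epsilon=0$ of a smoothing. To see this, choose a curve in
an atlas through the geometric generic point, and spread it out.

Suppose now that a smoothing is given by actual maps over an affine or
formal part of $\cP$, and that $s$ depends only on $\epsilon$. If $v_j$
are functions on that part, divisible by $\epsilon$, then the equations
$w_j=v_j$ cut out a smoothing over $\C[[\epsilon]]$ with the same central
fiber. It is flat because these equations reduce to a regular sequence
modulo $\epsilon$.

\begin{lemma}\label{slice}
\begin{enumerate}
\item[(i)] For $\cP=B$ we have $[G^\pi]_0=[G^\pi]^\nv$.
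\item[(ii)] Let $\cP=\PP^1$ and let $F$ be a very general fiber of $\pi$.
A point of $\cY_F$ whose image lies in $\cY_X^\nv$ lies in $\cY_F^\nv$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Let $\Lambda$ be a sufficiently large smooth formal family of
coordinate changes $\gamma$ of $B$ at the positions of the bubbles. The
map $\Lambda\times\fM\to\Map_\fM(E,B)$ sending $(\gamma,C,\rho)$ to
$(C,\gamma\rho,\rho|_E)$ is formally smooth. This is because
$H^1(E,\rho^*T_B)=0$ and, by (\ref{ideal}), every section of $\rho^*T_B$
on $E$ extends to a neighborhood. So its base change
$\Lambda\times\cY^\pi\to\cY_X$ is formally smooth. It preserves the locus
without bubbles, hence $[\cY_X^\nv]$ pulls back to $[\cY^{\pi,\nv}]$.

(ii). As $F$ varies, the points in question form countably many
algebraic families. For very general $F$ it suffices to treat a general
member of a family which dominates $B$. Take a smoothing in $X$ in which
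$w_1$ is a coordinate on $B$, and extend it to the formal neighborhood of
each bubble. There $\pi f=w_1+\epsilon a(x,w,\epsilon)$, where $x$ is a
coordinate on $\PP^1$. Put $w_j=0$ for $j>1$, solve $\pi f=0$ for $w_1$,
and substitute. This gives a smoothing in $F$.
\end{proof}

\subsection{Degeneration formula}

\begin{lemma}\label{split}
Suppose that all nodes are forbidden. Then $[G]_u$ and $[G^\pi]_u$ commute
with restriction to smooth subfamilies of $S$. Where a node cuts $\cP$
into two pieces, they are the Gysin pullbacks, along the diagonal of $X$,
of the products of the classes of the pieces.
\end{lemma}

For $G^\pi$, the piece not containing $B$ parametrizes maps to $X$
contracted by $\pi$.

\begin{proof}
Local coordinates at the bubbles identify $\cY_X$, formally at any point,
with the product of $S$ and one factor for each bubble. The normal cone
of a product is the product of the normal cones, and the divisors of the
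factors add. So the cycle defining $[G]_u$ is flat over $S$ and restricts
to the product of the cycles of the pieces. The stack of maps is the
derived fiber product over $X$ of the stacks of the pieces. Functoriality
of Gysin maps proves the lemma.
\end{proof}

Let $F$ be a smooth projective variety. Let $\C^*$ act on $\PP^1$ with
tangent weight $z$ at $0$. Let $Z_d$ be the stack $G$ of degree $d$ for
the target $F$ and $\cP=\PP^1$, with $\infty$ forbidden. Its fixed locus
is proper, so $ev_{\infty*}$ is defined by localization. For
$\tau,\alpha\in\cH(F)$ put
$$
I(\tau,u,z)\alpha=\sum_{d\geq0}t^d\,
ev_{\infty*}\big(e^{\tau(0)/z}\alpha(0)\cap[Z_d]_u\big).
$$
This is a power series in $t,\tau$, whose coefficients are polynomials in
$u,z,z^{-1}$. Modulo $t$ it is $e^{\tau/z}\alpha$. We abbreviate
$I(0,0,z)$ to $I(z)$. A series is {\em regular} if it contains no negative
power of $z$.

\begin{lemma}\label{poly}
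The product of $I(\tau,u,-z)^*$ with each of $I$, $z\partial_\alpha I$,
$zu\partial_uI$ and $(zt\partial_t+H)I$ is regular. Here $I=I(\tau,u,z)$,
and $\partial_\alpha$ is the derivative in $\tau$ along $\alpha$.
\end{lemma}

\begin{proof}
Let $G_d$ be the proper stack in which $\infty$ is not forbidden. Since
$[0]-[\infty]=z$, we have $z\kappa_\tau=\tau(0)-\tau(\infty)$. We claim that
\begin{equation}\label{graph}
\sum_dt^d\int_{[G_d]_u}e^{\kappa_\tau}\alpha(0)\alpha'(\infty)
=\big(I(\tau,u,z)\alpha,\ I(\tau,u,-z)\alpha'\big).
\end{equation}
Degenerate $\PP^1$ to the normal cone of $\infty$ and forbid the new node.
The group acts trivially on the base of this degeneration. Fixed maps are
constant on principal components and have bubbles only at $0$ and
$\infty$. So each fixed locus is proper over the base, and its
contribution is constant. On the special fiber, Lemma \ref{split} gives
(\ref{graph}).

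The left side of (\ref{graph}) is regular. It remains so after inserting
one more class at $0$, which gives the assertion for $z\partial_\alpha$.
The class $H(0)$ equals $ev_\infty^*H+dz$ on $Z_d$, so it gives
$zt\partial_t+H$. The class $h(0)$ restricts to $e_0z$ at the divisor
$e_0[0]+e_\infty[\infty]$, so it gives $zu\partial_u$.
\end{proof}

\section{Naive invariants of based sections}\label{based}

Let $\pi:X\to B$ have connected fibers of dimension $n\geq1$. Choose very
general points $b_1,\cdots,b_k\in B$, with $k\geq2g+1$, and a function $y$
on $B$ with polar divisor $\sum b_i$. Put $F_i=\pi^{-1}(b_i)$.

Let $\cP$ be the blowup of $B\times\A^1$ at the points $(b_i,0)$, and let
$s$ be the coordinate on $\A^1$. Let $B_0$ and $x_i$ be the strict
transforms of $B\times0$ and $b_i\times\A^1$. The function $x=sy$ maps
$\cP$ to $\PP^1$. It vanishes on $B_0$, has its poles on the $x_i$, and is
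a coordinate on each exceptional line. Let $\C^*$ scale $s$ and $x$ with
weight $z$.

We apply construction (b) with the sections $x_i$ forbidden and the nodes
allowed. We make one change: throughout this section $\cI$ is replaced by
$\cI(-NB_0)$, where $N\geq md+2g$. The naive cycle is the closure of the
locus with $s\neq0$ and no bubbles. Call the resulting stack $Z_d^\pi$,
and put
$$
K(z)=z\sum_dt^d\,ev_*[Z^\pi_d]^\nv,\qquad ev:Z_d^\pi\to F_1\times\cdots\times F_k.
$$
We keep only the component of $K$ in $\bigotimes\cH(F_i)$. Write $I_i(z)$
for the series $I(z)$ of $F_i$.

We treat $K$ and $I(z)$ together. For the latter, take the trivial
fibration $F\times\PP^1$ with $k=1$ and $x=y$, omit $s$ and $B_0$, and add a
marked point on $C$ over $0$. By translation invariance, the part of
$\mathcal C$ over $\A^1$ is the product of $\A^1$ and $\rho^{-1}(0)$. So the
naive class of the marked space computes the insertions $\alpha(0)$. Below,
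$Z$ denotes either of these two stacks, and $\cY$ its local model.

\subsection{A vanishing theorem}

Let $\mathcal T=T_X(-\log\sum F_i)$. Choose $m$ so that $\mathcal T(mH)$ and
the $T_{F_i}(mH)$ are also globally generated.

\begin{prop}\label{vanish}
If $M\geq md+N+4g+4$, then at every point of $Z$,
$$H^1\Big(C,f^*\mathcal T\otimes\cI\big(M\textstyle\sum x_i-(2g+4)x_1\big)\Big)=0.$$
\end{prop}

\begin{proof}
Let $P$ be a principal component. For each node, let $C'$ be the side not
containing $P$. Locally on $\fM$ it is a Cartier divisor on $\mathcal C$.
Put $E_P=m\sum\deg(C')\,C'$, summed over all nodes. The degree of
$\cO(-E_P)$ on a component is $m$ times its weight, diminished by $md$ on
$P$. So $\cO(-E_P)$ can serve as $\mathcal L$ in (\ref{ideal}). We obtain
maps $\cO(-E_P-NB_0)\to\cI$, each generically onto along $P$.

The line bundle
$f^*\cO(-mH)\big(-E_P-NB_0+M\sum x_i-(2g+4)x_1\big)$ has degree at least
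$2g$ on $B$ and non-negative degree elsewhere. Its tensor product with
the globally generated bundle $f^*\mathcal T(mH)$ therefore has no $H^1$.
The cokernel of the sum of our maps is supported on bubbles and points.
By (\ref{ideal}), its tensor product with $f^*\mathcal T$ has no $H^1$
either.
\end{proof}

We now build a holomorphic virtual neighborhood, in the sense of \cite{R},
by allowing poles at the $x_i$. Embed $X$ in $\PP(V)$ by $H$. For general
coordinates $X_0,X_1,\cdots$, put $\varpi=(X_1/X_0,\cdots,X_n/X_0)$. A
{\em chart} is an affine open subset of $\prod F_i$ on each factor of
which $\varpi$ is defined and \'etale. Finitely many charts cover
$\prod F_i$.

Take a compact set of maps in $Z$ over a point $(p_i)$ of a chart. For
large $R$, these maps have no bubbles over $|x|>R/2$, and there they stay
close to the $p_i$. Let $\nu_i(x)$ be small $\C^n$-valued polynomials of
degree $\leq M$ without constant term. Near the $p_i$, reglue
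$X\times_B\cP$ along $|x|=R$ by $\varpi=\varpi'+\nu_i(x)$. Let $T$ be the
analytic stack of stable sections of this family, near the given compact
set. Thus $T$ parametrizes sections over $|x|\leq R$ for which $\varpi f$
extends to $|x|\geq R$ with polar parts $\nu_i$. The locus $\nu=0$ is $Z$.

Let $T^\circ\subset T$ be the locus of smooth domains and $T^\nv$ its
closure. Let $\cJ\to Z$ be the vector bundle of polar parts of order
$\leq M$ of $f^*T_{X/B}$ at the $x_i$. The chart identifies its fibers
with the space of the $\nu$.

\begin{cor}\label{cone}
The normal cones of $\{\nu=0\}$ in the spaces $T^\nv$ glue to an effective
algebraic cycle in $\cJ$. Its intersection with the zero section is
$[Z]^\nv$. In particular, $[Z]^\nv$ does not depend on $N$.
\end{cor}

\begin{proof}
The regluing does not affect $E$, so $T$ maps to $\cY$. The obstruction
space of this map is $H^1(f^*T_{X/B}\otimes\cI(M\sum x_i))$, where
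$T_{X/B}$ is the tangent complex. There is a triangle
$$T_{X/B}\longrightarrow\mathcal T\longrightarrow\pi^*T_B(-\textstyle\sum b_i).$$
By Proposition \ref{vanish}, the obstruction space is a quotient of $H^0$
of the sheaf $\beta^*T_B(-\sum b_i)\otimes\cI(M\sum x_i)$. This sheaf has no
$H^1$, so its $H^0$ is spanned by a finite dimensional space $\Lambda$ of
sections defined locally on $\fM$.

These sections are vector fields on the fibers of $\cP-\bigcup x_i$.
Their formal flows change $\rho$ without changing $\beta|_E$. They give a
map $T\times\Lambda\to\cY$, which is formally smooth by the choice of
$\Lambda$. Since the flows preserve smoothness of the domain, the preimage
of the naive cycle is $T^\nv\times\Lambda$.

Now $Z$ is cut out of $T\times\Lambda$ by $\nu$ and the coordinates of
$\Lambda$. So $\cJ\oplus\Lambda$ is a local atlas of the normal bundle
stack of $Z\to\cY$. In this atlas, the specialization of the naive cycle
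is the product of the stated cone with $\Lambda$. Its Gysin pullback along
the global map from $\cJ$ to the normal bundle stack is therefore the
stated cone. Functoriality gives the formula for $[Z]^\nv$, in which $N$
does not appear once $M$ is large.
\end{proof}

\subsection{General point insertions}

\begin{prop}\label{enum}
Let $p\in\prod F_i$ be general. The locus of smooth domains in
$ev^{-1}(p)$ is unobstructed, and the restriction of $[Z]^\nv$ to
$ev^{-1}(p)$ is the fundamental class of its closure.
\end{prop}

\begin{proof}
Let $f$ be a section through $p$. By generic smoothness, the bundle
$y_*f^*T_{X/B}$ on $\PP^1$ is generated by its sections at $\infty$. Hence
$H^1(f^*T_{X/B}(-\sum b_i))=0$, which is the first assertion.

For the second, let $Z'$ be a component of the preimage of the naive
cycle which dominates $\prod F_i$. We must show that a general point of
$Z'$ is a limit of sections with smooth domain. Take a smoothing of $Z'$
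in $\cY$ over $\C[[w,\epsilon]]$, at a point where $ev$ is submersive in
$w$. Lift it to $T\times\Lambda$, extending the given family at
$\epsilon=0$, and project to $T$. We get a smoothing $f(w,\epsilon)$ whose
only defect is that it has poles at the $x_i$, divisible by $\epsilon$.

We may assume that $s$ depends only on $\epsilon$. If $s$ is a unit, use
the $\C^*$-action. Otherwise $s$ is a unit times a power of $\epsilon$, and
we change the coordinate $\epsilon$.

Substitute $w=\sum_{j\geq1}\epsilon^jv_j(x)$, where the $v_j$ are vectors
of polynomials in $x$. Expand the $k$ branches of $\varpi f$ at $x=\infty$.
The choice of $v_j$ changes their coefficient of $\epsilon^j$ by
$D(x)v_j(x)$, where $D=\partial_w(\varpi f)|_{w=\epsilon=0}$ is a matrix
over $\C[[x^{-1}]]$. The matrix $D(\infty)$ is the differential of $ev$, so
it is surjective. Hence $Dv_j$ can have any prescribed polar part, and we
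can remove the poles order by order. The result is a smoothing in $Z$.
\end{proof}

\begin{lemma}\label{Kpoly}
The series $c(z)=\big(\bigotimes I_i(-z)^*\big)K(z)$ is regular. If
$G_d^\pi$ is the space of stable sections of degree $d$ over $B$, then
$$
\big(c(0),\alpha_1\otimes\cdots\otimes\alpha_k\big)
=\sum_dt^d\int_{[G^\pi_d]^\nv}\alpha_1(b_1)\cdots\alpha_k(b_k).
$$
\end{lemma}

Here $\alpha_i\in\cH(F_i)$, and $\alpha_i(b_i)=\kappa_{\iota_*\alpha_i}$
for the inclusion $\iota:F_i\to X$.

\begin{proof}
Allow bubbles over the $x_i$. The resulting stack is proper over $\A^1$.
So $z$ times the naive integral of $\prod\alpha_i(x_i)$ is the integral
over the fiber $s=0$, which is regular. Its value at $z=0$ is the
non-equivariant integral over any fiber, for instance $s=1$.

To compute it, degenerate $\cP$ to the normal cone of $\bigcup x_i$ and
forbid the new nodes. Consider the special fiber of the naive cycle. The
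degeneration is trivial away from the new lines. A bubble on a new line
is smoothable in $X$, hence in $F_i$ by Lemma \ref{slice}(ii). So this
special fiber is supported on
$\cY^{\pi,\nv}\times\prod\cY^\nv_{F_i}$. It has multiplicity one, as we see
on the locus without bubbles. The proof of (\ref{graph}) now shows that
the integral is $(K(z),\bigotimes I_i(-z)\alpha_i)$.
\end{proof}

\subsection{A growth estimate}

In estimates, $C$ denotes a constant independent of $d$.

\begin{definition}
Let $\cG$ be the set of series $\sum t^da_d(z)$, whose coefficients are
Laurent polynomials with values in a finite dimensional space, such that
for $d\geq1$ the exponents of $a_d$ lie in $[-Cd,Cd]$ and
$|a_d(z)|\leq C^d$ on the circle $|z|=1/d$. Let $\cG_+$ be the set of its
regular elements.
\end{definition}

If $j\leq d$ and $|z|=1/d$, then $|a_j(z)|\leq C^j(d/j)^{Cj}\leq C'^d$.
Hence $\cG$ is closed under products. It is also stable under
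$zt\partial_t$ and division by $z$. For regular series the maximum
principle gives $|a_j(z)|\leq C^j$ on $|z|\leq1/j$. So an element $1+O(t)$
of $\cG_+$ has its inverse in $\cG_+$.

We need coordinates on $Z$. For a linear form $\ell$ on $V$, the
pushforward under $x$ of the divisor of $\ell\circ f$ is defined by a
binary form of degree $d$, which has degree $k$ in $\ell$. This Chow form
is a polynomial $\Phi(x)\in\Sym^kV\otimes\C[x]$, defined up to a scalar. At
a general $x$ it is a product of vectors representing the $k$ values of
$f$. Its coefficient of $x^d$ is nonzero exactly when there is no bubble
over the $x_i$. Thus $(\Phi,s)$ is a proper equivariant map from $Z$ to the
vector bundle
$$
\mathcal A=\chi\oplus\bigoplus_{j=1}^d\Sym^kV\otimes\cO(1,\cdots,1)\otimes\chi^j
$$
over $\prod F_i$, where $\chi$ has weight $z$. It is injective on the locus
of smooth domains. In the case of $I(z)$ we omit the first summand, and
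add to the base a factor $F$ for the marked point.

\begin{prop}\label{growth}
The series $I(z)$ and $K(z)$ belong to $\cG$.
\end{prop}

\begin{proof}
Take $N$ and $M$ of size $O(d)$. We use B\'ezout's theorem in the following
form \cite[Example 12.3.1]{F}. The irreducible components of a system of
equations of bounded degree in $O(d)$ variables have total degree at most
$C^d$. Degrees of effective cycles do not increase under linear
projections or flat limits.

\smallskip\noindent
{\em Step 1. In a fixed chart, $T^\circ$ is generically open in a variety
of degree at most $C^d$.}

First extend $\Phi$ to $T$. Let $p_i\in F_i$ be the point whose coordinates
are the constant terms of $\varpi f$ at $x_i$. On $|x|\leq R$, normalize
the Chow form so that its $X_0^k$-coefficient is a monic polynomial $Q$ of
degree $d$. Let $\Phi$ be the polynomial of degree $d$ which is congruent
to it modulo $Q$ and has leading coefficient $p_1\cdots p_k$. Shrink $T$
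around a fiber of $Z\to\mathcal A$. Then $(\Phi,s,\nu)$ is proper over a
neighborhood of the image point.

On $T^\circ$ we have $s\neq0$, and we rewrite all polynomials in $y=x/s$.
Along a section, $T_{X/B}$ is a direct summand of $\mathcal T$. So
Proposition \ref{vanish} and semicontinuity show that $T^\circ$ is smooth,
and that its members can be deformed with arbitrary $1$-jets at any two
points.

The map $((X_0:\cdots:X_n),\pi)$ from $X$ to $\PP^n\times B$ has finitely
many base points. It is quasi-finite elsewhere, and generically \'etale
along every reduced fiber component. Let $\cO_B$ denote the ring of
functions on $B-\{b_i\}$, which is free over $\C[y]$. Choose a form
$\mathfrak b\in\cO_B[X_0,\cdots,X_n]$ vanishing to order one on the
horizontal components of the branch divisor.

A general $f\in T^\circ$ avoids the base points. It meets the horizontal
components of $\{X_0\mathfrak b=0\}$ in $X$ transversely, at general
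points, with distinct general values of $y$. Let $q_j(y)$ be the monic
polynomial whose roots are the values at which $f$ meets a ramification
component of index $j$. Put $G_a=Q\cdot(X_a/X_0)\circ f$ for
$1\leq a\leq n$. These are elements of $\cO_B$ with poles of order at most
$d+M$. With $\Nm$ the norm from $\C(B)$ to $\C(y)$, we have:
\begin{enumerate}
\item[(1)] $Q\cdot\Nm(\xi_0+\sum\xi_aG_a/Q)$ is a polynomial in $y$ and
the indeterminates $\xi$.
\item[(2)] $\prod q_j^{\,j}$ divides $\Nm\,\mathfrak b(Q,G_1,\cdots,G_n)$.
\item[(3)] Modulo $Q$, the pair $(\Phi,y)$ satisfies the equations of the
cone of products of $k$ points of $X$ lying over $y$, and $\Phi$ projects
to the polynomial in (1). Its leading coefficient is $p_1\cdots p_k$.
\item[(4)] At $b_i$, the functions $G_a/Q$ have polar parts $\nu_i$ and
constant terms $\varpi(p_i)$.
\end{enumerate}
If there is a marked point, we also record that its image lies over
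$\varpi f(0)$.

These are identities of bounded degree among a bounded number of
polynomials and truncated series of length $O(d)$. Introduce the cofactors
and the powers of $s$ as further unknowns. We obtain equations of bounded
degree in $O(d)$ variables. There are polynomially many such systems,
according to the degrees of the $q_j$.

Consider a solution close to the one given by $f$. By (1), the functions
$G_a/Q$ still have poles on only one sheet over each root of $Q$. So they
define a map to $\PP^n$ close to that of $f$. Near a ramification point
the projection has the form $(v,v')\mapsto(v^j,v')$, and (2) allows us to
extract the $j$-th root. Hence the map lifts to a member of $T^\circ$. The
other unknowns are determined by (3) and (4) up to finitely many choices.
So the solution set has the same local dimension as $T^\circ$. Since
$(Q,G_a,p_i,s)$ determines $f$, this proves Step 1.

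\smallskip\noindent
{\em Step 2. The degree of the cone.}

By Step 1, the pushforward of $[T^\nv]$ under $(\Phi,s,\nu)$ is a subcycle
of the restriction of one algebraic cycle of degree at most $C^d$, which
depends only on the chart. The normal cone of $\{\nu=0\}$ is the flat limit
under dilation of $\nu$, and its formation commutes with proper
pushforward.

Next degenerate $\cJ$ to its associated graded bundle for the order of
the pole,
$$\cJ'=\bigoplus_i\bigoplus_{j=1}^MT_{F_i}\otimes\chi^{-j}.$$
In a chart this is one more limit under rescaling of coordinates. Push the
limit of the cone forward to $\mathcal A\oplus\cJ'$. We get an invariant
effective cycle $\Gamma$, of degree at most $C^d$ in every chart. By
Corollary \ref{cone},
\begin{equation}\label{euler}
ev_*[Z]^\nv=0^*[\Gamma]\,/\,e(\mathcal A).
\end{equation}

\smallskip\noindent
{\em Step 3. The class of the cone.}

Write each $T_{F_i}$ as a quotient of a sum of line bundles and pull
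$\Gamma$ back. It now lies in a sum of $O(d)$ line bundles from a fixed
finite list, with weights $O(d)$. Take its closure in the projective
completion, polarized by the tautological class plus a fixed multiple of
$H$. The sections of this polarization have bounded degree in the charts,
so the closure has degree at most $C^d$.

The torus which scales the line bundles degenerates $\Gamma$ to
$\sum m_J\Gamma_J$. Here $\Gamma_J$ is a coordinate subbundle over a
subvariety $Y_J$ of the base, $m_J\geq0$, and $\sum m_J\deg Y_J\leq C^d$. The
class of $\Gamma_J$ is $[Y_J]$ times $O(d)$ factors $\delta+jz$, with $\delta$
in a fixed finite set and $j=O(d)$. On $|z|=1/d$ each factor is bounded,
and the norm of $[Y_J]$ is at most $C\deg Y_J$. Finally, $1/e(\mathcal A)$ is
bounded there by a polynomial in $d$ times a fixed power of $d^d/d!$. All
exponents in (\ref{euler}) are $O(d)$. This proves the proposition.
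\end{proof}

\subsection{A nonvanishing theorem}

Fix a very general $p=(p_i)$. The fiber $\mathcal A_p$ has positive
weights. The equivariant integral ${\rm vol}(Y)$ of $1$ over an invariant
subvariety $Y\subset\mathcal A_p$ is a positive multiple of $z^{-\dim Y}$.
If $a$ is a homogeneous function of weight $w$, not zero on $Y$, then
\begin{equation}\label{vol}
wz\,{\rm vol}(Y)={\rm vol}({\rm div}\,a|_Y).
\end{equation}
For real $z>0$, discarding components therefore decreases the volume.

Let $K_d$ and $I_{i,d}$ be the coefficients of $t^d$. Put
$$
\lambda_d(z)=(K_d,[pt]^{\otimes k}),\qquad
\varphi_{i,d}(z)=(I_{i,d}1,[pt]).
$$
By Proposition \ref{enum}, $\lambda_d/z$ is the volume of the closure of the
space of sections through $p$. Likewise $\varphi_{i,d}$ is the volume of
the closure of the space of maps $\PP^1\to F_i$ sending $\infty$ to $p_i$.
In particular both are non-negative for $z>0$, and $\varphi_{i,0}=1$.

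\begin{lemma}\label{ineq}
Suppose that the $F_i$ are rationally connected. There is an integer $e$
such that, for $0<z\leq1/d$,
\begin{enumerate}
\item[(i)] $|(I_{i,d}\alpha,[pt])|\leq C|\alpha|\,\varphi_{i,d}(z)$;
\item[(ii)] $\lambda_d(z)\geq\sum_{d_1+\cdots+d_k=d-e}\ \prod_i\varphi_{i,d_i}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Let $\alpha$ have degree $2l$. As in Step 3, degenerate the image of
the marked space in $\mathcal A_p\times F_i$ to a positive sum of products
of coordinate subspaces with subvarieties of $F_i$. This gives
$|(I_{i,d}\alpha,[pt])|\leq C|\alpha|(I_{i,d}H^l,[pt])$. The last pairing is
the volume of the closure of the maps with $f(0)$ in $l$ general
hyperplanes. These conditions are given by functions $\ell(\Phi(0))$ of
weight $d$. By (\ref{vol}) the volume is at most $(dz)^l\varphi_{i,d}$.

(ii). There is a section through any point of $\prod F_i$, by \cite{GHS}
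and \cite[IV.6.10]{K1}. As in Proposition \ref{enum}, some section $f_0$
therefore has $H^1(f_0^*T_{X/B}(-\sum b_i))=0$. Let $e$ be its degree and
$j$ the dimension of the corresponding $H^0$.

Choose general points $c_1,\cdots,c_j\in B$, and hyperplanes $\ell_l$ through
$f_0(c_l)$ which impose independent conditions on this $H^0$. We may assume
that $\ell_l$ misses the other points of $f_0$ over $y(c_l)$. Near $f_0$,
the sections with $\ell_l(f(c_l))=0$ for all $l$ form a family which is
\'etale over $\prod F_i$. Its image is an open set $U$, and we may take $p$
in $U$.

For each $i$ choose a component of the space of maps of degree $d_i$ to
$F_i$ sending $\infty$ to $p_i$, and a general member $f_i$. Translating
the domain shows that $(f_i(0))\in U$. So we can attach the $f_i$ to a
section of our family, and obtain a point of $Z^\pi_d$ with $s=0$. At this
point $H^1(f^*T_{X/B}(-\sum x_i))=0$. Hence $ev^{-1}(p)$ is smooth there,
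and $s$ and the $\ell_l(f(c_l))$ are part of a coordinate system.

For $s\neq0$, the condition $\ell_l(f(c_l))=0$ is locally the vanishing of
$\Phi(sy(c_l))$ on $\ell_l$, a function of weight $d$. Cut by these $j$
functions in turn, discarding unwanted components, and then cut by $s$.
The result contains the closure of the set of all $x^e\prod\Phi(f_i)$. The
multiplication map on these spaces is finite and generically injective,
because the $p_i$ are distinct. For the same reason, different choices of
components have different images. So (\ref{vol}) gives
$(dz)^j\lambda_d\geq\sum\prod\varphi_{i,d_i}$, and $dz\leq1$.
\end{proof}

\begin{theorem}\label{nonvanish}
Suppose that the $F_i$ are rationally connected. There is no
$\Theta\in\cG_+$ with
\begin{equation}\label{absurd}
\big(K(z),[pt]^{\otimes k}\big)=z\Big(\Theta(z),\bigotimes_iI_i(z)^*[pt]\Big).
\end{equation}
\end{theorem}

\begin{proof}
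Suppose that there is. Fix a small real $t>0$, let $D$ be a large integer,
and put $z=1/D$. Define
$$S_i=\sum_{d\leq D/2k}t^d\varphi_{i,d}(z)\geq1.$$
For $D/2k<d\leq D$, Proposition \ref{growth} gives
$\varphi_{i,d}(z)\leq(2k)^{Cd}\varphi_{i,d}(1/d)\leq C'^d$. So for small $t$,
independent of $D$, we have $\sum_{d\leq D}t^d\varphi_{i,d}(z)\leq2S_i$. The
sum $\sum_{d\leq D}t^d|\Theta_d(z)|$ is bounded independently of $D$, because
$\Theta\in\cG_+$.

Add the terms of degree at most $D$ on both sides of (\ref{absurd}). By
Lemma \ref{ineq},
$$
t^e\prod S_i\ \leq\ \sum_{d\leq D}t^d\lambda_d(z)\ \leq\ \frac CD\prod S_i .
$$
This is impossible for large $D$.
\end{proof}

\begin{cor}\label{naiveghs}
If the $F_i$ are rationally connected, then some naive integral
$\int_{[G^\pi_d]^\nv}\alpha_1(b_1)\cdots\alpha_k(b_k)$ is nonzero.
\end{cor}

\begin{proof}
Otherwise $c(0)=0$ by Lemma \ref{Kpoly}, so $c/z\in\cG_+$. By Lemma
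\ref{poly}, $\eta_i=I_i(-z)^*I_i(z)=1+O(t)$ lies in $\cG_+$. We have
$K=(\bigotimes I_i\eta_i^{-1})c$. Then (\ref{absurd}) holds with
$\Theta=(\bigotimes\eta_i^{-1})c/z$, a contradiction.
\end{proof}

\section{A comparison theorem}

We first compare the naive and virtual invariants of sections. For
$\tau\in\cH(X)$ put
$$
\mathcal F(\tau,u)=\sum_dt^d\int_{[G^\pi_d]_u}e^{\kappa_\tau}
\ \in\ \mathcal R=\Q[u][[t,\tau]].
$$
By (\ref{ends}), $\mathcal F(\tau,1)$ is the generating function of the
primary genus $g$ invariants of $X$ in section classes. By Lemma
\ref{slice}(i), $\mathcal F(\tau,0)$ is its naive version.

\begin{theorem}\label{compare}
There is a vector field $\xi\in t\,\cH(X)\otimes\mathcal R$ such that
$\partial_u\mathcal F=\partial_\xi\mathcal F$. In particular, if
$\mathcal F(\tau,1)=0$, then $\mathcal F(\tau,0)=0$.
\end{theorem}

\begin{proof}
For $b\in B$, degenerate $B$ to the normal cone of $b$. The limit is
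$B\cup P_b$ with $P_b=\PP(T_bB\oplus\C)$, and $b$ specializes to the origin
of $P_b$. We do this in a family over all $b\in B$, including the critical
values of $\pi$.

Use J. Li's expanded degenerations \cite{Li1} for the product of $X$ with
this family of curves. Our maps have contact order one, so his moduli
space is the stack $G^\pi$ for the expanded curves, with all nodes
forbidden. It is proper over the base. As in \cite{Li2}, the class of the
special fiber is the sum of the boundary divisor classes, indexed by the
splittings of the degree. Lemma \ref{split} evaluates each of them.

Let $\gamma$ be either a class $\alpha\in\cH(X)$ or the symbol $h$, so that
$\gamma(b)$ is a cohomology class depending on $b$. We obtain, in
$H^*(B)\otimes\mathcal R$,
\begin{equation}\label{relative}
\sum_dt^d\int_{[G_d^\pi]_u}e^{\kappa_\tau}\gamma(b)=\big(\Sigma,R(\gamma)\big).
\end{equation}
Here $\Sigma$ collects the invariants of sections relative to $b$, and is
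independent of $\gamma$. The class $R(\gamma)$ collects the invariants of
maps from $P_b$ to $X$ contracted by $\pi$, relative to $\infty$, with the
insertion $e^{\kappa_\tau}\gamma(0)$. Both are pushed forward to $X$ by the
relative evaluation map.

Since the family $P_b$ is associated to the line bundle $T_B$, the class
$R(\gamma)$ is a polynomial in $c_1(T_B)$. Thus it lies in
$\cH(X)\otimes\cH(B)\otimes\mathcal R$. Constant maps give
$R(\alpha)=\alpha+O(t)$. So $R$ extends to an invertible
$\cH(B)\otimes\mathcal R$-linear operator. Moreover $R(h)$ is divisible by
$tu$, because $h$ vanishes when $e=0$. Hence $R(h)=R(u\xi')$ for some $\xi'$
divisible by $t$. By (\ref{relative}), we may replace $h(b)$ by $u\xi'(b)$
on the left side.

Now integrate over $b\in B$. The class $h(b)$ gives the number $e$, that
is, the operator $u\partial_u$. The class $\alpha(b)$ gives $\kappa_\alpha$.
Its product with the point class of $B$ gives $\kappa_{\alpha\cdot[F]}$,
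where $F$ is a fiber. This proves the differential equation.

The equation shows that the lowest nonzero coefficient of $\mathcal F$ in
$t$ is independent of $u$. The last assertion follows.
\end{proof}

For Theorem \ref{mrc} we need the corresponding statement for $I(z)$. Let
$F$ be a smooth projective variety, with dual bases $\phi_a,\phi^a$ of
$\cH(F)$. At $u=1$, virtual localization gives the fundamental solution of
the quantum differential equation \cite{G}:
\begin{equation}\label{fund}
I(\tau,1,z)\alpha=\alpha+\sum_{A,l,a}\frac{t^{H\cdot A}}{l!}
\Big\langle\alpha,\tau,\cdots,\tau,\frac{\phi_a}{z-\psi}\Big\rangle^F_{0,A}\phi^a .
\end{equation}
Here $\tau$ occurs $l$ times. This series satisfies
$(zt\partial_t+H)I=I\circ(H\star_\tau)$, where $\star_\tau$ is the quantum
product.

\begin{theorem}\label{mirror}
There is a canonical $\tau(t)\in t\,\cH(F)[[t]]$ such that
$$I(z)=L(z)P(z),\qquad L(z)=I(\tau(t),1,z),$$
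with $P=1+O(t)\in\cG_+$ and $L(-z)^*L(z)=1$.
\end{theorem}

\begin{proof}
Order by order in $t$ and $\tau$, factor $I(\tau,u,z)=LP$ uniquely, with
$L=1+O(z^{-1})$ and $P$ regular. By Lemma \ref{poly}, $L(-z)^*L(z)$ is
regular, hence equal to $1$. The same lemma shows that
$$
A_\alpha=L^{-1}z\partial_\alpha L,\qquad A_u=L^{-1}z\partial_uL,\qquad
A=L^{-1}(zt\partial_t+H)L
$$
are regular. They have no positive powers of $z$, so they are independent
of $z$. Equality of mixed derivatives then shows that the $A_\alpha$ and
$A_u$ commute.

Modulo $t$, the operator $A_\alpha$ is the cup product with $\alpha$, and
$A_u=0$. So there is a unique vector field $\xi=O(t)$ with $A_u1=A_\xi1$.
Since the vectors $A_\alpha1$ span, $A_u=A_\xi$. Thus $L$ is constant along
the flow of $\partial_u-\partial_\xi$, which converges $t$-adically. The
flow carries $(\tau,u)=(0,0)$ to a point $(\tau(t),1)$, where $L=I$ by
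(\ref{fund}).

It remains to estimate $P$ at $\tau=u=0$. The inverse of $I$ is
$(I(-z)^*I(z))^{-1}I(-z)^*$, so it lies in $\cG$. Hence
$\Omega=I^{-1}(zt\partial_t+H)I$ lies in $\cG_+$. We have
$zt\partial_tP=P\Omega-AP$ and $A_0=\Omega_0=H$. The coefficient of $t^d$ is
$$
(dz+{\rm ad}_H)P_d+A_d=\Omega_d+\sum_{0<j<d}(P_j\Omega_{d-j}-A_{d-j}P_j).
$$
Since ${\rm ad}_H$ is nilpotent, $(dz+{\rm ad}_H)^{-1}$ is a fixed polynomial
in $(dz)^{-1}$ without constant term. Applying it to the right side and
taking the regular part gives $P_d$. By induction, $P_d$ has degree $O(d)$
in $z$.

For a polynomial $a=\sum a_iz^i$, put $\|a\|_d=\sum|a_i|d^{-i}$. This norm is
submultiplicative and decreases with $d$. The numbers
$n_d=\|P_d\|_d+|A_d|+\|\Omega_d\|_d$ therefore satisfy
$$n_d\leq C^d+C\sum_{0<j<d}n_jn_{d-j}.$$
So $\sum n_dt^d$ is majorized by the convergent solution of a quadratic
equation. Hence $P\in\cG_+$.
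\end{proof}

\section{Rationally connected fibrations}

\subsection{The MRC fibration in algebraic geometry}

We recall two facts. A smooth projective variety $X$ has a dense open
subset $X^\circ$ and a smooth projective morphism $X^\circ\to B^\circ$ with
rationally connected fibers, such that every rational curve meeting a very
general fiber lies in it \cite[IV.5]{K1}. This is the MRC fibration.

Secondly, let $X^\circ\to B^\circ$ be any smooth projective fibration on a
dense open subset of $X$. Then the monodromy invariant classes of a fiber
are restrictions of classes on $X$ \cite[4.1.1]{De}.

\subsection{The class of the fiber}

\begin{prop}\label{fiber}
Let $\iota:F\to X$ be a very general fiber of a smooth projective morphism
$X^\circ\to B^\circ$ with rationally connected fibers, where $X^\circ$ is
open and dense in $X$. Let $\mathcal S$ be a set of curve classes containing
those of all curves in $F$. Suppose that every genus zero stable map with
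class in $\mathcal S$ which meets $F$ lies in $F$. Then the chains with
classes in $\mathcal S$ preserve $\iota_*\cH(F)$, and one of them sends
$[pt]$ to a nonzero multiple of $[F]$.
\end{prop}

\begin{proof}
Stable maps close to one in $F$ lie in fibers, and the normal bundle of
$F$ is trivial. So for $A\in\mathcal S$,
\begin{equation}\label{restrict}
\langle\iota_*a,\gamma_1,\cdots,\gamma_l\rangle^X_{0,A}
=\sum_{\iota_*A'=A}\langle a,\iota^*\gamma_1,\cdots,\iota^*\gamma_l\rangle^F_{0,A'}.
\end{equation}
This proves the first assertion. For the second we may assume $\dim F>0$.

Take $L,P,\tau(t)$ from Theorem \ref{mirror}, and put
$\sigma(z)=L(z)^*[pt]$. We claim that
\begin{equation}\label{pairing}
(\sigma(z),\sigma(z))\neq0.
\end{equation}
Apply Section \ref{based} to $F\times\PP^1\to\PP^1$ with $k=2$, and let $e$
be the degree of a constant section. By Lemma \ref{Kpoly} and
(\ref{graph}),
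$$(c(0),\alpha\otimes\alpha')=t^e(P(0)\alpha,P(0)\alpha').$$
The series $\theta=(L^{-1})^{\otimes2}K=\big((P(-z)^*)^{-1}\big)^{\otimes2}c$
lies in $\cG_+$. By the last formula, $\theta=t^e\sum\phi_a\otimes\phi^a+z\theta'$
with $\theta'\in\cG_+$. Therefore
$$
(K,[pt]\otimes[pt])=t^e(\sigma,\sigma)+z(\theta',\sigma\otimes\sigma).
$$
Since $\sigma=(P^*)^{-1}I^*[pt]$, the last term has the form of the right
side of (\ref{absurd}). Theorem \ref{nonvanish} now gives (\ref{pairing}).

Next we show that $\tau(t)$ is monodromy invariant. In each degree, the
cycles of Section \ref{naive} can be formed relative to $B^\circ$. Over a
dense open subset they are flat and restrict to the cycles of the fibers.
The fundamental group of this subset surjects onto that of $B^\circ$. So
the coefficients of $I(\tau,u,z)$ are monodromy equivariant, and the
canonical series $\tau(t)$ is invariant. Its coefficients are therefore
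restricted from $X$.

For fixed $\tau$, the adjoint of the quantum differential equation gives
$zt\partial_t\sigma=H\star_\tau\sigma$, because $H\cup[pt]=0$. The initial
term is $e^{\tau/z}[pt]$. Solve this recursively in $t$, and then substitute
$\tau=\tau(t)$. We see that each coefficient of $\sigma$ is a combination of
images of $[pt]$ under composites of the operators on the right side of
(\ref{restrict}).

These operators are self-adjoint. So (\ref{pairing}) gives a composite
$O$ with $(O[pt],[pt])\neq0$, which means that $O[pt]$ has a nonzero
component in $H^0(F)$. The corresponding chain of $X$ is homogeneous. By
(\ref{restrict}) it sends $[pt]$ to a nonzero multiple of $[F]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mrc}]
Apply Proposition \ref{fiber} to the MRC fibration, with $\mathcal S$ the
set of all classes. We obtain
$$[F]\in W(X)\subset\iota_*\cH(F).$$
So the lowest nonzero graded piece of $W(X)$ has degree
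$2(\dim X-\dim F)$ and is spanned by $[F]$. The space $W(X)$ is a symplectic
deformation invariant.
\end{proof}

\subsection{Sections and horizontal curves}

\begin{proof}[Proof of Theorem \ref{ghs}]
If the fibers are points, then $X=B$ and there is nothing to prove.
Otherwise Corollary \ref{naiveghs} shows that $\mathcal F(\tau,0)\neq0$. By
Theorem \ref{compare}, $\mathcal F(\tau,1)\neq0$. So some primary invariant
in a section class $A$ is nonzero.

Since $[F]\cdot A=1$, we may add any number of insertions $[F]$ without
changing this invariant. Apply Proposition \ref{fiber} with $\mathcal S$ the
set of classes contracted by $\pi$. It allows us to replace $k$ of these
insertions by $O[pt]$, where $O$ is a chain with classes in $\mathcal S$.
Lemma \ref{chain} then gives a nonzero invariant with $k$ point
insertions, whose class is again a section class.
\end{proof}

Finally, we obtain the lifting statement of \cite[Question 1.7]{T2}.

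\begin{cor}
Let $\pi:X\to Y$ be a surjective morphism of smooth projective varieties
with rationally connected general fiber, and suppose that $Y$ is uniruled.
Then $X$ has a nonzero invariant
$\langle\kappa\mid[pt],\cdots\rangle^X_{0,A}$ with $\pi_*A\neq0$.
\end{cor}

\begin{proof}
By \cite{GHS}, rational curves through a general point of $Y$ lift to $X$.
So the MRC fiber $F$ of $X$ has larger dimension than the general fiber
$F'$ of $\pi$. By Proposition \ref{fiber}, some chain $O$ sends $[pt]$ to a
nonzero multiple of $[F]$. Chains whose classes are contracted by $\pi$
preserve the image of $\cH(F')$, which does not contain $[F]$. So some
class in $O$ is not contracted. All its classes are effective, so their
sum is not contracted. Choose $\alpha$ with $([F],\alpha)\neq0$, and apply
Lemma \ref{chain} to $\langle O[pt],\alpha,1\rangle^X_{0,0}$.
\end{proof}

\begin{thebibliography}{999}
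\bibitem[AP]{AP} D. Aranha, P. Pstr\c agowski, The intrinsic normal cone for
Artin stacks, arXiv:1909.07478.
\bibitem[B]{B} K. Behrend, Gromov-Witten invariants in algebraic geometry,
Invent. Math. 127(1997), 601-617.
\bibitem[Br]{Br} A. Braverman, Instanton counting via affine Lie algebras I,
CRM Proc. Lecture Notes 38(2004), 113-132.
\bibitem[CK]{CK} I. Ciocan-Fontanine, B. Kim, Wall-crossing in genus zero
quasimap theory and mirror maps, Algebr. Geom. 1(2014), 400-448.
\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES
40(1971), 5-57.
\bibitem[Dr]{Dr} V. Drinfeld, The Grinberg-Kazhdan formal arc theorem and the
Newton groupoids, arXiv:1801.01046.
\bibitem[F]{F} W. Fulton, Intersection theory, 2nd ed., Springer, 1998.
\bibitem[G]{G} A. Givental, Equivariant Gromov-Witten invariants, Int. Math.
Res. Not. 1996, no. 13, 613-663.
\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, Families of rationally
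connected varieties, J. Amer. Math. Soc. 16(2003), 57-67.
\bibitem[HP]{HP} D. Halpern-Leistner, A. Preygel, Mapping stacks and
categorical notions of properness, Compositio Math. 159(2023), 530-589.
\bibitem[HR]{HR} J. Hu, Y. Ruan, Positive divisors in symplectic geometry,
arXiv:0802.0590.
\bibitem[I]{I} H. Iritani, Convergence of quantum cohomology by quantum
Lefschetz, J. Reine Angew. Math. 610(2007), 29-69.
\bibitem[Kh]{Kh} A. A. Khan, Intersection theory on derived stacks,
arXiv:1909.01332.
\bibitem[K1]{K1} J. Koll\'ar, Rational curves on algebraic varieties,
Springer, 1996.
\bibitem[K2]{K2} J. Koll\'ar, Low degree polynomial equations: arithmetic,
geometry and topology, European Congress of Mathematics (Budapest, 1996),
Vol. I, Birkh\"auser, 1998, 255-288.
\bibitem[Li1]{Li1} J. Li, Stable morphisms to singular schemes and relative
stable morphisms, J. Diff. Geom. 57(2001), 509-578.
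\bibitem[Li2]{Li2} J. Li, A degeneration formula of GW-invariants, J. Diff.
Geom. 60(2002), 199-293.
\bibitem[LT]{LT} J. Li, G. Tian, Comparison of algebraic and symplectic
Gromov-Witten invariants, Asian J. Math. 3(1999), 689-728.
\bibitem[MP]{MP} D. Maulik, R. Pandharipande, A topological view of
Gromov-Witten theory, Topology 45(2006), 887-918.
\bibitem[O]{O} A. Okounkov, Lectures on K-theoretic computations in
enumerative geometry, arXiv:1512.07363.
\bibitem[R]{R} Y. Ruan, Virtual neighborhoods and pseudo-holomorphic curves,
Turkish J. Math. 23(1999), 161-231.
\bibitem[St]{St} J. Starr, Symplectic invariance of rational surfaces on
K\"ahler manifolds, arXiv:1803.06412.
\bibitem[Ta]{Ta} N. Tausik, Gromov-Witten nonvanishing and symplectic
deformations of toric varieties, arXiv:2611.13422.
\bibitem[T1]{T1} Z. Tian, Symplectic geometry of rationally connected
threefolds, Duke Math. J. 161(2012), 803-843.
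\bibitem[T2]{T2} Z. Tian, Towards the symplectic Graber-Harris-Starr theorems,
arXiv:1208.4340.
\bibitem[T3]{T3} Z. Tian, Symplectic geometry and rationally connected
4-folds, arXiv:1208.4343.
\bibitem[VZ]{VZ} R. Vakil, A. Zinger, A desingularization of the main
component of the moduli space of genus-one stable maps into $\PP^n$, Geom.
Topol. 12(2008), 1-95.
\bibitem[V]{V} C. Voisin, Rationally connected 3-folds and symplectic
geometry, arXiv:0801.1396.
\end{thebibliography}

\end{document}
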